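\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\fF}{\mathfrak F}
\newcommand{\bK}{\mathbb K}\newcommand{\R}{\mathbb R}
\newcommand{\br}{\mathbf r}\newcommand{\bs}{\mathbf s}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\qed}{\hfill$\Box$}
\begin{document}
\title{The maximal coarse Baum-Connes conjecture for spaces which admit an iterated fibred coarse embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define iterated fibred coarse embeddings and prove the maximal coarse Baum-Connes conjecture for bounded geometry spaces which admit one. This covers towers, of any length, of spaces with fibred coarse embeddings into Hilbert space. In particular it covers FCE-by-FCE extensions, for which only injectivity was known. A step of the tower may also be a coarse embedding into Hadamard manifolds of unbounded dimension or into a Banach space with Property (H). For spaces which coarsely embed into these targets we prove the usual coarse Baum-Connes conjecture as well.
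\end{abstract}
\tableofcontents

\section{Introduction}

The purpose of this paper is to define {\em iterated fibred coarse embeddings} (Definition 2.3) and to establish the following theorem.

{\bf Theorem 1.1.} {\it Every discrete metric space with bounded geometry which admits an iterated fibred coarse embedding satisfies the maximal coarse Baum-Connes conjecture.}

Bounded geometry means that balls of each fixed radius have uniformly bounded cardinality. For such a space $X$, higher indices give a map $\mu$ from the $K$-homology $\lim_d K_*(P_d(X))$ of the Rips complexes to the $K$-theory of the Roe algebra $C^*(X)$. They also give a map $\mu_{\max}$ to the $K$-theory of the maximal Roe algebra \cite{GWY}. The coarse Baum-Connes conjecture and its maximal version predict that these maps are bijective. Some hypothesis is necessary: $\mu_{\max}$ need not be surjective \cite{WY12}, and by a recent preprint \cite{OAI} it need not be injective.

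Yu \cite{Yu00} proved that $\mu$ is bijective when $X$ coarsely embeds into Hilbert space. Chen, Wang and Yu \cite{CWY} proved that $\mu_{\max}$ is bijective when $X$ has a fibred coarse embedding (FCE) into Hilbert space, and Finn-Sell \cite{FS} gave a groupoid approach to this theorem. Building on \cite{GLWZ}, Guo, Wang and Zhang extended it to fibrations with FCE base and Property A fibres \cite{GWZ1}, and later to finite products of FCE spaces \cite{GWZ2}. Deng and Guo \cite{DG} treated $\mu$ for fibrations with coarsely embeddable base and fibre. For FCE-by-FCE extensions, Deng, Guo, Wang and Yu \cite{DGWY} proved injectivity; surjectivity is recorded as open in \cite{GWZ1}. Beyond Hilbert space, Wang, Xie, Yu and Zhu \cite{WXYZ} proved bijectivity of $\mu$ for subspaces of $\ell^p$. For general Hadamard manifolds \cite{SW}, Banach spaces with Property (H) \cite{CWY2} and admissible Hilbert-Hadamard spaces \cite{GW}, the results known to us give injectivity or rational injectivity.

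An iterated fibred coarse embedding is a succession of maps, none of which need be a coarse embedding. Each map has only to deal with the sets on which the earlier maps are bounded. The most concrete case of Theorem 1.1 is the following.

{\bf Corollary 1.2.} {\it Let $X=X_0\to X_1\to\cdots\to X_m=\{\mathrm{pt}\}$ be bornologous maps between discrete metric spaces with bounded geometry. Suppose that, for each $i$ and $R$, the preimages in $X_{i-1}$ of the $R$-balls of $X_i$ admit, uniformly, either
\begin{itemize}
\item[(a)] fibred coarse embeddings into Hilbert space, or
\item[(b)] coarse embeddings into Hadamard manifolds of arbitrary dimensions, into an admissible Hilbert-Hadamard space, or into a Banach space with Property (H).
\end{itemize}
Then $\mu_{\max}$ is an isomorphism for $X$. In particular it is an isomorphism for spaces with an FCE-by-FCE structure.}

The case $m=1$, (a) is the theorem of \cite{CWY}. The two alternatives cannot be merged: the conclusion is false for fibred embeddings into a Hadamard manifold (Remark 2.8). We do not claim a converse to Theorem 1.1. The method gives two further results.

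{\bf Theorem 1.3.} {\it Let $X$ be a discrete metric space with bounded geometry whose finite subsets uniformly admit coarse embeddings as in (b). Then the usual coarse Baum-Connes conjecture holds for $X$.}

{\bf Theorem 1.4.} {\it Let $X$ be the coarse disjoint union of the Cayley graphs of finite groups $\Lambda_n$, each with $d$ marked generators. Suppose that every accumulation point of $(\Lambda_n)$ in the space of marked groups has a finite series of normal subgroups with a-T-menable quotients. Then $\mu_{\max}$ is an isomorphism for $X$.}

No uniformity is assumed in Theorem 1.4. By contrast, an FCE of this $X$ requires the limit groups to be uniformly a-T-menable \cite{MS}.

Several ideas come from earlier work. The inductive form of Definition 2.3 is modelled on decomposition complexity \cite{GTY}, and the passage from a space to the fibres of a map is modelled on the theorem for group extensions \cite{OO}. We use the coarse groupoid \cite{STY} and Yu's localization algebra and swindle \cite{Yu97}, in a crossed product form close to \cite{Ni}. The weighted Bott-Dirac operator and the scaling of the affine action are due to Higson and Kasparov \cite{HK}, and to Tu \cite{Tu} for groupoids. Building the twisted algebra from the operator itself follows \cite[Chapter 12]{WY20}. Almost flat Bott elements for the targets in (b) appear in \cite{SW,KY,CWY2}. Our main contribution is Theorem 6.5. It requires no properness, so it can be iterated, and it yields surjectivity for the targets in (b).

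Section 2 contains the definition and examples, and Section 3 recalls the assembly map and groupoid crossed products. Section 4 reduces the conjecture to the vanishing of an obstruction group. Section 5 twists this group by coefficients and decomposes it. Section 6 proves the Bott periodicity statements and Theorem 1.1. Section 7 proves Theorems 1.3 and 1.4.

Throughout, $X$ is a discrete metric space with bounded geometry, balls are closed, and $\Delta_r=\{(x,y):d(x,y)\le r\}$. We fix a separable infinite dimensional Hilbert space $\cH_0$ and write $\cK=\cK(\cH_0)$.

\section{Iterated fibred coarse embeddings}

A real kernel $k$ on a set is of {\em negative type} if it is symmetric, vanishes on the diagonal, and satisfies $\sum t_it_jk(x_i,x_j)\le0$ whenever $\sum t_i=0$. A family of maps $f$ is {\em uniformly bornologous} if $d(f(x),f(y))\le\rho_+(d(x,y))$ for a common non-decreasing function $\rho_+$.

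{\bf Definition 2.1.} A family of metric spaces is of {\em fibred Hilbert type} if there are non-decreasing functions $\rho_1,\rho_2,\kappa$ on $[0,\infty)$, with $\rho_1\to\infty$, such that the following holds. Each member $Y$ has a base point $o$ and, for each $r>0$, a function $k_r$ on the pairs of points of $Y\setminus B(o,\kappa(r))$ at distance less than $r$. This function is of negative type on each subset of diameter less than $r$, and
$$\rho_1(d(y,y'))\le k_r(y,y')\le\rho_2(d(y,y')).$$

A fibred coarse embedding \cite[Definition 2.1]{CWY}, with section $s$ and trivializations $t_C$, gives such kernels: put $k_r(y,y')=\|t_C(y)s(y)-t_C(y')s(y')\|^2$. The compatibility of the trivializations makes this independent of $C$. Uniformity in Corollary 1.2(a) means that $\rho_1,\rho_2,\kappa$ are common to the family.

{\bf Definition 2.2.} A {\em Bott family} is a family of proper metric spaces $M$, each homeomorphic to some $\R^{2d}$, $d\ge 1$, together with homotopy equivalences $\sigma_y:M\setminus\{y\}\to S^{2d-1}$ for $y\in M$. We require that for all $r,\varepsilon>0$ there is $R>r$, independent of $M$, such that
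$$\|\sigma_y(v)-\sigma_{y'}(v)\|<\varepsilon\quad\text{whenever } d(y,y')\le r,\ d(v,y)\ge R.$$
A family of metric spaces is of {\em Bott type} if the finite subsets of its members coarsely embed, with common control functions, into members of one Bott family.

Both types pass to families which uniformly coarsely embed into the given one. For Definition 2.1, pull back the kernels and choose a base point whose image minimizes the distance to $o$ up to an error of $1$.

Let $\cC$ be a family of subsets of $X$ and $k$ a function on $X\times X$. We write $\cC[k\le R]$ for the family of all subsets $D$ of members of $\cC$ such that $k\le R$ on $D\times D$. Suppose that $\cC$ is {\em disjoint}, that is, its members are pairwise disjoint, and that maps $f_C$ from the members to metric spaces are given. Then we put $d_f(x,y)=d(f_C(x),f_C(y))$ for $x,y\in C\in\cC$, and $d_f=0$ on all other pairs.

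{\bf Definition 2.3.} Let $\fF$ be the smallest collection of families of subsets of $X$ which contains $\cC$ in each of the following cases.
\begin{itemize}
\item[(F1)] The members of $\cC$ have uniformly bounded diameter.
\item[(F2)] There are $\cD_1,\dots,\cD_j\in\fF$ such that each member of $\cC$ lies in a member of some $\cD_i$.
\item[(F3)] There is a function $\ell:X\to[0,\infty)$ such that $\fF$ contains $\{C\cap B(x,\ell(x)):x\in C\in\cC\}$ and, for every $R$, contains $\{C\cap\ell^{-1}[0,R]:C\in\cC\}$.
\item[(F4)] There is $k:X\times X\to[0,\infty)$, bounded on each $\Delta_r$ and of negative type on each member of $\cC$, such that $\cC[k\le R]\in\fF$ for every $R$.
\item[(F5)] $\cC$ is a disjoint family of finite sets, and there are uniformly bornologous maps $f_C:C\to M_C$ into members of a Bott family such that $\cC[d_f\le R]\in\fF$ for every $R$.
\end{itemize}
We say that $X$ admits an {\em iterated fibred coarse embedding} if $\{X\}\in\fF$.

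The iteration may be transfinite, and no quotient space has to exist.

{\bf Lemma 2.4.} {\it Let $\cC$ be disjoint and let $f_C:C\to Y_C$ be uniformly bornologous, where $(Y_C)$ is of fibred Hilbert type or of Bott type. If $\cC[d_f\le R]\in\fF$ for every $R$, then $\cC\in\fF$.}

{\bf Proof.} Let $a\ge0$ be a function which is uniformly bornologous on the members of $\cC$. Apply (F4) to the kernel equal to $(a(x)-a(y))^2$ within members and to $0$ elsewhere, and then apply (F2). This reduces us to showing, for each $S>0$, that $\fF$ contains the two disjoint families of slices $C\cap a^{-1}[jS,(j+2)S)$, with $j$ even or with $j$ odd. Let $\cD$ be one of them.

In the Bott case take $a=d(\cdot,x_0)$ for some $x_0\in X$. The slices are finite, so (F5) and (F2) give $\cD\in\fF$.

In the Hilbert case take $a=d(f_C(\cdot),o_C)$. For $D\in\cD$ put $a_D=\inf_Da$. Let $\ell_D$ be the largest integer $l\in[1,a_D]$ with $\kappa(\rho_+(2l)+1)<a_D$, or $0$ if there is none. Put $\ell=\ell_D$ on $D$ and $\ell=0$ off the slices. Define
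$$k(x,y)=k_{\rho_+(2\ell_D)+1}(f_C(x),f_C(y))\quad\text{for }x,y\in D\subset C,\ 0<d(x,y)\le2\ell_D,$$
and $k=0$ otherwise. Then $k$ is bounded on each $\Delta_r$. On each $D\cap B(x,\ell_D)$ it is of negative type and at least $\rho_1\circ d_f$. By (F4) and (F2), these sets form a family in $\fF$. A bound on $\ell_D$ bounds $a_D$, and hence the diameter of $f_C(D)$. So $\{D:\ell_D\le R\}\in\fF$ for every $R$, and (F3) gives $\cD\in\fF$. \qed

{\bf Theorem 2.5.} {\it Let $X=X_0\to\cdots\to X_m=\{\mathrm{pt}\}$ be bornologous maps of bounded geometry spaces. Suppose that for all $i,R$ the family of preimages in $X_{i-1}$ of the $R$-balls of $X_i$ is of fibred Hilbert type or of Bott type. Then $X$ admits an iterated fibred coarse embedding.}

{\bf Proof.} Let $\cC_{i,R}$ consist of the preimages in $X$ of the $R$-balls of $X_i$. Then $\cC_{0,R}\in\fF$ by (F1). Suppose $\cC_{i-1,R'}\in\fF$ for all $R'$. Since $X_i$ has bounded geometry, $\cC_{i,R}$ is a finite union of disjoint families. Lemma 2.4 applies to each of them, with the restrictions of $X\to X_{i-1}$. So $\cC_{i,R}\in\fF$ by (F2). Finally, $\cC_{m,0}=\{X\}$. \qed

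{\bf Example 2.6.} The even dimensional Hadamard manifolds form a Bott family. Fix a global orthonormal frame, and let $\sigma_y(v)$ be the unit vector at $v$ pointing away from $y$. This map has degree $\pm1$ on a small sphere about $y$. By triangle comparison, the angle between $\sigma_y(v)$ and $\sigma_{y'}(v)$ is at most $\arcsin(r/R)$. In odd dimensions we pass to $M\times\R$. An admissible Hilbert-Hadamard space \cite{GWuY} is the closure of an increasing union of convex subsets isometric to Hadamard manifolds. It is therefore of Bott type.

A real Banach space has Property (H) \cite{KY} if it has increasing finite dimensional subspaces $V_n$ with dense union, and a uniformly continuous map $\phi$ from the unit sphere of $\bigcup V_n$ to a Hilbert space, which restricts to a degree one map from the sphere of each $V_n$ onto the unit sphere of a subspace of the same dimension. Put $\sigma_y(v)=\phi((v-y)/\|v-y\|)$ on $V_n$. When $\dim V_n$ is odd, first replace $V_n$ by $V_n\oplus_2\R$ and $\phi$ by $(v,t)\mapsto(\|v\|\phi(v/\|v\|),t)$. This gives a Bott family, so the Banach space is of Bott type.

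{\bf Example 2.7.} Let $1\to N_n\to\Lambda_n\to Q_n\to1$ be extensions of finite groups with generating sets of bounded size. Give $N_n$ the subspace metric and $Q_n$ the quotient metric. An FCE-by-FCE structure \cite{DGWY} means that $\bigsqcup N_n$ and $\bigsqcup Q_n$ admit FCEs. Consider $\bigsqcup\Lambda_n\to\bigsqcup Q_n\to\{\mathrm{pt}\}$. Apart from finitely many finite sets, the preimage of an $R$-ball under the first map is the $R$-neighbourhood of a coset of some $N_n$. These sets uniformly coarsely embed into $\bigsqcup N_n$, so Theorem 2.5 applies. It also applies directly to the fibrations of \cite{GWZ1,DG} and to finite products of FCE spaces.

Thus Corollary 1.2 follows from Theorem 1.1.

{\bf Remark 2.8.} Let $X$ be a box space of a cocompact lattice in $Sp(n,1)$, $n\ge2$. The lattice has property (T), so $\mu_{\max}$ is not an isomorphism \cite[Section 7]{WY12}. However, the construction of \cite[Theorem 2.2]{CWY} gives a fibred coarse embedding of $X$ into quaternionic hyperbolic space. Also, if $\ell\to\infty$ slowly, the balls $B(x,\ell(x))$ uniformly coarsely embed into Hilbert space. Hence Theorem 1.1 becomes false if the kernel in (F4) may depend on the member, or if disjointness is dropped from (F5).

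\section{The assembly map and crossed products}

Let $Q$ be a proper metric space coarsely equivalent to $X$. Let $\cH$ be a separable Hilbert space with a faithful nondegenerate representation of $C_0(Q)$ of infinite multiplicity. The locally compact operators of finite propagation on $\cH$ form a $*$-algebra $\mathbb C[Q]$. Its norm closure is $C^*(Q)$ and its enveloping $C^*$-algebra is $C^*_{\max}(Q)$. A class in $K_*(Q)$ is represented by an operator $F$ on $\cH$ of finite propagation which is invertible modulo $\mathbb C[Q]$. Its indices in the two completions define $\mu$ and $\mu_{\max}$, on taking $Q=P_d(X)$ and $d\to\infty$.

The localization algebra $C_L^*(Q)$ is generated by the bounded uniformly continuous functions $[0,\infty)\to\mathbb C[Q]$ whose propagation tends to $0$. Truncating $F$ by finer and finer partitions of unity and interpolating linearly gives a Lipschitz path $F(t)$ whose propagation is bounded and tends to $0$. The index of this path in $K_*(C_L^*(Q))$ is the local index.

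{\bf Theorem 3.1.} (\cite{Yu97,QR}) {\it The local index map $K_*(Q)\to K_*(C^*_L(Q))$ is an isomorphism.}

All groupoids below are \'etale, locally compact and Hausdorff. The range and source maps are $\br,\bs$, and $H^z=\br^{-1}(z)$. The coarse groupoid $G=\bigcup_r\overline{\Delta_r}\subset\beta(X\times X)$ is principal and $\sigma$-compact, with unit space $\beta X$ \cite{STY}. It is covered by the compact open bisections which are closures of graphs of partial translations. A function bounded on each $\Delta_r$ extends continuously to $G$.

For a $C_0(H^0)$-algebra $A$ and an open set $O$, put $A(O)=C_0(O)A$. An {\em $H$-algebra} is a $C_0(H^0)$-algebra with isomorphisms $A(\bs V)\to A(\br V)$ over the open bisections $V$, compatible with restrictions and products. If $f\in C_c(H)$ is supported in an open bisection and $a\in M(A)$, the {\em translate} $\tau_f(a)$ is given by $\tau_f(a)(\br g)=f(g)\,g\cdot a(\bs g)$. The notation $\tau_f$ always presumes such an $f$. We say that $a$ is {\em locally in} $A$ if $C_0(H^0)a\subset A$.

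The crossed product $A\rtimes H$ is the enveloping $C^*$-algebra of the convolution algebra $C_c(H,A)$. Tensor products are maximal and balanced over the unit space. We use the following standard facts.
\begin{itemize}
\item[(C1)] Tensor products and crossed products are exact. They commute with inductive limits and with $C_0(T,\cdot)$ for a locally compact space $T$. Crossed products also commute with directed unions of open subgroupoids.
\item[(C2)] If $O\subset H^0$ is open with saturation $HO$, then $A(O)\rtimes H|_O$ is Morita equivalent to $A(HO)\rtimes H$.
\item[(C3)] If $Z$ is an $H$-space and $A$ is a $Z\rtimes H$-algebra, then $A\rtimes(Z\rtimes H)=A\rtimes H$.
\item[(C4)] If $e\in M(A)$ is a full invariant projection, then $eAe\rtimes H$ is a full corner of $A\rtimes H$.
\end{itemize}
For \'etale groupoids these need no separability. The point to check is that the convolution algebra $S$ of an ideal, a reduction or a full corner inherits its universal norm from the ambient convolution algebra $T$. For this, induce representations of $S$ through the module $TS$. The inner product is positive: given $\xi\in TS$, a partition of unity or an approximate unit provides $v_i$ with $v_i^*\xi\in S$ and $\sum(v_i^*\xi)^*(v_i^*\xi)$ arbitrarily close to $\xi^*\xi$. An element $a$ supported in a bisection acts boundedly, because $\|a\|^2-a^*a$ is a square in $M(A)$.

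\section{Reduction to an obstruction algebra}

Give the finitely supported probability measures on $X$ the metric
$$d(\nu,\nu')=\sup\{|\nu(f)-\nu'(f)|:f\text{ is $1$-Lipschitz}\}.$$
Let $\Sigma(x,R)$ be the simplex of measures supported in $B(x,R)$. Let $\cH(x,R)$ be the space of square summable $\cH_0$-valued functions on its rational points. All these Hilbert spaces lie in the corresponding space for the rational measures on $X$.

{\bf Definition 4.1.} Let $E_R=\prod_{x}\cK(\cH(x,R))$. Let $L_R$ be the closure, in the supremum norm, of the algebra of bounded uniformly continuous functions $f=(f_x):[0,\infty)\to E_R$ such that the propagation of $f_x(t)$ tends to $0$ uniformly in $x$. Let $N_R=\{f\in L_R:f(0)=0\}$. Write $E,L,N$ for the inductive limits as $R\to\infty$.

These limits are $G$-algebras: $\ell^\infty(X)$ acts by multiplication, and partial translations move the index $x$. Evaluation at $0$ gives an exact sequence $0\to N\to L\to E\to0$.

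{\bf Proposition 4.2.} {\it If $K_*(N\rtimes G)=0$, then $\mu_{\max}$ is an isomorphism.}

{\bf Proof.} Put $Q_R=\bigcup_x\Sigma(x,R)$, so that $P_R(X)\subset Q_R\subset P_{2R}(X)$. Form $\mathbb C[Q_R]$ on the module $\bigoplus_x\cH(x,R)$. It consists of the bounded matrices, supported in some $\Delta_r$, with compact entries $\cH(y,R)\to\cH(x,R)$. Thus $\bigcup_R\mathbb C[Q_R]$ is a dense subalgebra of $C_c(G,E)$. Any representation of it is contractive on an element $a$ supported on one partial translation, since $a^*a$ lies in some $C^*$-algebra $E_R$. So it extends to $C_c(G,E)$, and
$$E\rtimes G=\lim_R C^*_{\max}(Q_R).$$

Let $\mathbb L_R$ be the algebra of bounded uniformly continuous functions $[0,\infty)\to\mathbb C[Q_R]$ whose propagation is bounded and tends to $0$. In the same way, $\bigcup_R\mathbb L_R$ is dense in $L\rtimes G$. This gives a surjection $L\rtimes G\to\lim_RC_L^*(Q_R)$. It maps the contractible ideal $C_0([0,\infty),E\rtimes G)$ onto the contractible ideal $\lim_RC_0([0,\infty),C^*(Q_R))$.

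The induced map of quotients is isometric. Indeed, for $f\in\mathbb L_R$ and large $t$, the matrix $f(t)$ is supported in $\Delta_{2R+1}$, which is a union of some number $n_R$ of partial translations. So the norm of $f$ in the first quotient is at most $n_R\limsup_t\|f(t)\|$. Applying this to the powers of $f^*f$ removes the constant. By Theorem 3.1 we obtain $K_*(L\rtimes G)\cong\lim_RK_*(Q_R)$.

The path $F(t)$ associated with a cycle on $Q_R$ is a finite sum of multipliers of $L$ times partial translations. It is therefore a multiplier of the closure of $\mathbb L_R$ in $L\rtimes G$, and it is invertible modulo this closure. By naturality of the boundary map, its index in $K_*(L\rtimes G)$ maps to the local index, and evaluation at $0$ sends it to $\mu_{\max}[F]$. Hence $\mu_{\max}$ is identified with $K_*(L\rtimes G)\to K_*(E\rtimes G)$. Now use (C1). \qed

{\bf Lemma 4.3.} {\it $K_*(N\otimes_{\beta X}B)=0$ for every $C(\beta X)$-algebra $B$.}

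{\bf Proof.} It suffices to treat $N_R$. Choose isometries $w_{ij\nu}$ of $\cH_0$ with mutually orthogonal ranges, where $i,j\ge0$ are integers and $\nu$ is a rational measure. Put $\lambda_{ij}=\min\{1,i/(j+1)\}$, and define isometries of $\cH(x,R)$ by
$$V_{ij}(\delta_\nu\otimes\xi)=\delta_{(1-\lambda_{ij})\nu+\lambda_{ij}x}\otimes w_{ij\nu}\xi,$$
$$V_i(j+u)=\cos(\pi u/2)V_{ij}+\sin(\pi u/2)V_{i,j+1}\qquad(0\le u\le1).$$
Extend $f\in N_R$ by zero to $t<0$. For $s\in[0,1]$ put
$$\Phi(f)(t)=\sum_{i\ge0}V_i(t)f(t-i)V_i(t)^*,\quad \Phi_s(f)(t)=\sum_{i\ge0}V_{i+1}(t)f(t-i-s)V_{i+1}(t)^*.$$
These are orthogonal sums, finite for each $t$ and uniformly continuous in $t$.

Changing $i$ or $j$ by one changes $\lambda_{ij}$ by $O(1/j)$. So the $i$-th term has propagation at most $1-\lambda_{i,\lfloor t\rfloor}$ times that of the value of $f$ appearing in it, plus $O(R/t)$. For $i\le t-\sqrt t$ the second factor is small, and for larger $i$ the first is $O(t^{-1/2})$. Thus $\Phi$ and $\Phi_s$ are endomorphisms of $N_R$, and $(\Phi_s)$ is a homotopy.

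The isometry $V_0$ and the partial isometry $W=\sum_iV_{i+1}V_i^*$ are Lipschitz in $t$ and have propagation $O(R/t)$. They are therefore multipliers of $N_R$. We have $\Phi_0=W\Phi(\cdot)W^*$, and $\Phi$ is the orthogonal sum of $V_0(\cdot)V_0^*$ and $\Phi_1$. Everything is $\ell^\infty(X)$-linear and so passes to $N_R\otimes_{\beta X}B$. On the $K$-theory of this algebra we get $\Phi_*=\mathrm{id}+\Phi_*$. \qed

Let $\bK=\ell^\infty(X,\cK)$, and fix a rank one projection $e\in\cK$. Define
$$N^\sharp=\lim_j N\otimes\bK^{\otimes j},$$
with connecting maps $a\mapsto a\otimes e$. Lemma 4.3 holds for $N^\sharp$ by continuity.

{\bf Proposition 4.4.} {\it If $K_*(N^\sharp\rtimes G)=0$, then $\mu_{\max}$ is an isomorphism.}

{\bf Proof.} Pointwise tensor products and a unitary $\cH_0^{\otimes(j+1)}\cong\cH_0$ give an equivariant homomorphism $N\otimes\bK^{\otimes j}\to N$. Its composition with $N\to N\otimes\bK^{\otimes j}$ is conjugation by an invariant isometry in $M(N)$. So $K_*(N\rtimes G)$ injects into $K_*(N^\sharp\rtimes G)$, and Proposition 4.2 applies. \qed

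\section{Decompositions of twisted obstruction groups}

\subsection*{\it \S 5.1. Null groupoids and null families}

A {\em groupoid over} $H$ is a groupoid with a continuous homomorphism to $H$ which is injective on each range fibre. From now on $\pi:H\to G$ is a groupoid over $G$.

{\bf Definition 5.1.} For an $H$-algebra $B$, put
$$\cO_*(H,B)=K_*\big((N^\sharp\otimes_{\beta X}B)\rtimes H\big),$$
where $H$ acts diagonally through $\pi$. We call $H$ {\em null} if $\cO_*(H,B)=0$ for all $B$.

Permuting the tensor factors $\bK$ identifies $b\mapsto b\otimes e$ with a connecting map in the definition of $N^\sharp$. Hence
\begin{equation}\tag{5.1}
\cO_*(H,B)\longrightarrow\cO_*(H,B\otimes\pi^*\bK)\quad\text{is injective.}
\end{equation}

{\bf Lemma 5.2.} {\it Each of the following implies that $H$ is null.
\begin{itemize}
\item[(1)] The reductions to an open invariant set and to its complement are null.
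\item[(2)] There are open sets $O_i$, whose saturations cover $H^0$, with each $H|_{O_i}$ null.
\item[(3)] Every open $\sigma$-compact subgroupoid is null.
\item[(4)] $\pi(H)$ is relatively compact.
\item[(5)] $\pi(H^0)\subset X$.
\end{itemize}}

{\bf Proof.} Statements (1) and (3) follow from (C1). For (2), the reductions to the saturations $HO_i$ are null by (C2). Exactness gives the same for finite unions of them, and continuity gives it for $H^0$.

In case (4), $H$ is principal and $\#H^z$ is bounded. The sets $\{z:\#H^z\ge j\}$ are open and invariant, so by (1) we may assume that $\#H^z=j$ for all $z$. Given $z$, choose open bisections $V_1\subset H^0,V_2,\dots,V_j$ through the elements of $H^z$, with disjoint sources. Over $O=\bigcap\br V_i$ they exhaust the range fibres, so $H|_O=O$. This groupoid is null by Lemma 4.3, and (2) applies.

For (5), apply (4) and (2) to the open sets $H^0\cap\pi^{-1}(x)$, $x\in X$. \qed

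Let $G^{[m]}$ be the space of $m$-tuples in $G$ with a common range. For a family $\cC$, let $G_\cC^{[m]}$ be the closure of the set of tuples $((x,x_1),\dots,(x,x_m))$ with $x,x_1,\dots,x_m$ in one member of $\cC$. This set is clopen. Indeed, the range map identifies $G^{[m]}$ locally with $\beta X$, where the closure of any subset of $X$ is clopen.

{\bf Definition 5.3.} We say that $H$ is {\em subordinate} to $\cC$ if $\pi(H^z)^m\subset G_\cC^{[m]}$ for all $z$ and $m$. The family $\cC$ is {\em null} if every groupoid subordinate to it is null.

{\bf Proposition 5.4.} {\it The collection of null families obeys rules (F1), (F2) and (F3).}

{\bf Proof.} Let $H$ be subordinate to $\cC$. Rule (F1) is Lemma 5.2(4).

For (F2) it suffices to treat $\cC=\cD_1\cup\cD_2$. Let $Z_i$ be the set of $z$ with $\pi(H^z)^m\subset G^{[m]}_{\cD_i}$ for all $m$. It is closed because $H$ is \'etale. It is invariant because $(g,g_1,\dots,g_m)\mapsto(g^{-1}g_1,\dots,g^{-1}g_m)$ maps $G^{[m+1]}_{\cD_i}$ into $G^{[m]}_{\cD_i}$. If $z$ lay in neither $Z_i$, joining the two offending tuples would contradict subordination to $\cC$. So $H|_{Z_1}$ is subordinate to $\cD_1$, and the reduction to the complement is subordinate to $\cD_2$. Apply Lemma 5.2(1).

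For (F3), let $O_R\subset H^0$ be the preimage of the clopen set $\overline{\ell^{-1}[0,R]}$. Then $H|_{O_R}$ is subordinate to $\{C\cap\ell^{-1}[0,R]\}$. By Lemma 5.2(2), the reduction of $H$ to the saturation of $\bigcup O_R$ is null. Over the complement, each tuple is a limit of tuples from members of $\cC$ along which $\ell(x)\to\infty$ and the $d(x,x_i)$ stay bounded. So that reduction is subordinate to $\{C\cap B(x,\ell(x))\}$. Apply Lemma 5.2(1) again. \qed

\subsection*{\it \S 5.2. Algebras which are proper relative to a function}

Let $\psi:H\to[0,\infty)$ be continuous. We say that $\psi$ has {\em null fibres} if every groupoid over $H$ on which the pull-back of $\psi$ is bounded is null.

{\bf Definition 5.5.} An $H$-algebra $Q$ is {\em $\psi$-proper} if it has a central multiplier $0\le h\le1$ with the following properties, where $h_\delta=(h-\delta)_+$.
\begin{itemize}
\item[(P1)] $hQ$ generates $Q$ as a closed invariant ideal.
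\item[(P2)] For each $\delta>0$ there is $R$ such that $h_\delta\,\tau_f(h_\delta)=0$ whenever $\psi>R$ on the support of $f$.
\end{itemize}

{\bf Proposition 5.6.} {\it If $\psi$ has null fibres and $Q$ is $\psi$-proper, then $\cO_*(H,B\otimes Q)=0$ for all $B$.}

{\bf Proof.} The image of $C_0(H^0)$ and the translates of $h$ generate a commutative $H$-algebra $C_0(Z)$ in the centre of $M(Q)$. Thus $B\otimes Q$ is a $Z\rtimes H$-algebra, and $h$ is a continuous function on $Z$. Let $O_\delta=\{h>\delta\}$. By (P2), $\psi$ is bounded on $(Z\rtimes H)|_{O_\delta}$, so this groupoid is null. By (C2) and (C3), $\cO_*(H,\cdot)$ vanishes on the ideal of $B\otimes Q$ over the saturation of $O_\delta$. By (P1), these ideals have dense union as $\delta\to0$. \qed

\section{Bott periodicity without properness}

\subsection*{\it \S 6.1. Bott data}

We first recall a difference construction. Let $A\to M(I_m)$, $m\ge1$, be homomorphisms of $C^*$-algebras. Let $p_m,q_m\in M(I_m)$ be projections such that, for all $a\in A$,
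$$[a,q_m]=0,\qquad\|[a,p_m]\|\to0,\qquad a(p_m-q_m)\in I_m.$$
Let $A$ act on $I_\infty=\prod I_m/\bigoplus I_m$ by $(aq_m)$, and form the corresponding split extension $I_\infty\oplus A$. Besides $a\mapsto(0,a)$, it has the splitting $a\mapsto((a(p_m-q_m))_m,a)$. The difference of the two splittings defines
$$[p,q]:K_*(A)\to K_*(I_\infty)\to\textstyle\prod K_*(I_m)/\bigoplus K_*(I_m).$$
The second arrow exists because $\bigoplus K_*(I_m)$ injects into $K_*(\prod I_m)$, with quotient $K_*(I_\infty)$. The construction has three properties.
\begin{itemize}
\item[(D1)] It is natural for homomorphisms $I_m\to I'_m$ which intertwine the multipliers $aq_m$ and $aq'_m$ and send $a(p_m-q_m)$ to $a(p'_m-q'_m)$.
\item[(D2)] If $w_m\in M(I_m)$ are unitaries with $\|[a,w_m]\|\to0$ and $a(w_m-1)\in I_m$, then $[wpw^*,q]=[p,q]$. Indeed, $(w,1)$ is a unitary multiplier of the split extension.
\item[(D3)] If $p_m=q_m+e_m$, with $e_m$ a projection commuting with $A$, then $[p,q]$ is induced by the homomorphisms $a\mapsto ae_m$.
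\end{itemize}

For $K\subset H$, call a multiplier $a$ of an $H$-algebra {\em $(K,\varepsilon)$-invariant} if $\|\tau_f(a)-\tau_f(1)a\|\le\varepsilon\|f\|_\infty$ for all $f$ supported in $K$.

{\bf Definition 6.1.} A {\em $(K,\varepsilon)$-Bott datum} for $\psi$ consists of the following.
\begin{itemize}
\item[(B1)] An $H$-algebra $\cP$ with an invariant ideal $J$, such that $\cP/J$ is $\psi$-proper and $\cO_*(H,B\otimes J)=0$ for all $B$.
\item[(B2)] Projections $p,q\in M(\cP)$, with $q$ invariant, $p$ $(K,\varepsilon)$-invariant, and $p-q$ locally in $\cP$.
\item[(B3)] An $H$-algebra $\cT$ with orthogonal invariant projections $q_0,e\in M(\cT)$, such that $e$ is locally in $\cT$ and $b\mapsto b\otimes e$ induces an injection $\cO_*(H,B)\to\cO_*(H,B\otimes\cT)$ for all $B$.
\item[(B4)] An equivariant homomorphism $\ev:\cP\to\cT$ with $\ev(qa)=q_0\ev(a)$, and a $(K,\varepsilon)$-invariant unitary $w\in M(\cT)$ with $w-1$ locally in $\cT$, such that
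$$q_0+\ev(p-q)=w(q_0+e)w^*.$$
\end{itemize}
We say that $\psi$ {\em admits Bott data} if such a datum exists for every compact $K$ and every $\varepsilon>0$.

{\bf Proposition 6.2.} {\it If $H$ is $\sigma$-compact, and $\psi$ admits Bott data and has null fibres, then $H$ is null.}

{\bf Proof.} Take $(K_m,1/m)$-Bott data, where the interiors of the $K_m$ increase to $H$. Put $A=(N^\sharp\otimes B)\rtimes H$. Let $I_m$ and $I'_m$ be the same crossed products with $B$ replaced by $B\otimes\cP_m$ and $B\otimes\cT_m$. The algebra $A$ acts on them by multipliers. The elements $p_m$ and $w_m$ asymptotically commute with sections supported in a bisection, hence with all of $A$.

By (B1) and Proposition 5.6, $K_*(I_m)=0$. So $[p,q]=0$. By (D1)--(D3) and (B4), the image of $[p,q]$ under $\ev$ is induced by the maps $a\mapsto ae_m$. Thus each class in $K_*(A)$ vanishes in $K_*(I'_m)$ for large $m$. By (B3) it is zero. \qed

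\subsection*{\it \S 6.2. Functions of negative type}

The function $\psi$ is of {\em negative type} if $(g,g')\mapsto\psi(g^{-1}g')$ is of negative type on every $H^z$.

{\bf Proposition 6.3.} {\it If $H$ is $\sigma$-compact, every continuous $\psi$ of negative type admits Bott data.}

{\bf Proof.} {\it Step 1. The affine action and a weight.} Let $V_z$ be the real Hilbert space obtained from the finitely supported functions of sum zero on $H^z$, with
$$\|\xi\|^2=-\tfrac12\sum\xi(g)\xi(g')\psi(g^{-1}g').$$
Left translation gives orthogonal maps $U_g:V_{\bs g}\to V_{\br g}$. The vectors $b(g)=\delta_g-\delta_{\br g}$ satisfy $b(gg')=b(g)+U_gb(g')$ and $\|b(g)\|^2=\psi(g)$.

Choose $f_1,f_2,\ldots\in C_c(H,[0,1])$, each supported in a bisection, with no common zero. The sections $\xi_j(\br g)=f_j(g)b(g)$ make $V$ a continuous field with a continuous action. Let $T_0=\sum c_j|\xi_j\rangle\langle\xi_j|$, where $c_j>0$ and $\sum c_j\|\xi_j\|^2\le1/2$. Put
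$$\Phi=\sum_{j\ge1}2^{-j}\tau_{f_j},\qquad T=\sum_{m\ge0}2^{-m}\Phi^m(T_0).$$
Then $T$ is a compact operator on the field, $0\le T\le1$, and $T$ is injective on each fibre. Moreover $T\ge T_0$ and $\Phi(T)\le2T$.

From now on $g$ ranges over an arbitrary compact set, constants may depend on this set, and operators are taken at $\br g$. Put $T'=U_gT(\bs g)U_g^*$. The last two inequalities, applied to $g$ and $g^{-1}$, give
$$C^{-1}T\le T'\le CT,\qquad|b(g)\rangle\langle b(g)|\le CT.$$
Operator monotonicity gives $\|\log(T'+\delta)-\log(T+\delta)\|\le\log C$ for all $\delta>0$. Also $b(g)=T^{1/2}\zeta$ with $\|\zeta\|^2\le C$. So $\log T$ and $\log T'$ have the same domain, and
\begin{equation}\tag{6.1}
\|\log T'-\log T\|=O(1),\qquad\|(\log T)^jb(g)\|=O(1)\quad(j=0,1,2).
\end{equation}

{\it Step 2. The Bott-Dirac operator.} Let $\cF_z=\mathrm{Sym}(V_z^{\mathbb C})\otimes\Lambda(V_z^{\mathbb C})$ be the Fock space. Let $\gamma$ be the parity of the exterior degree and $e$ the projection onto the vacuum. For $v\in V_z$ put
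$$c(v)=(v\wedge)+(v\wedge)^*,\qquad W(v)=\exp(a^*(v)-a(v)),$$
where $a^*,a$ are the creation and annihilation operators on the symmetric factor. Then $c(v)^2=\|v\|^2$ and $W(v)W(v')=W(v+v')$.

Let $\beta$ be a self-adjoint operator on $V_z$. The $n$-particle space $\cF_z^{(n)}$ is the graded symmetric part of $(V_z\otimes\mathbb C^{1|1})^{\otimes n}$. On it put $\partial_\beta=\sum_{i=1}^n\beta^{(i)}s_i$. Here $\beta^{(i)}$ acts on the $i$-th factor, and $s_i$ is the odd flip of the $i$-th copy of $\mathbb C^{1|1}$. The $s_i$ are anticommuting symmetries. So $\partial_\beta$ is odd and self-adjoint, and $\partial_\beta^2=\sum_i(\beta^{(i)})^2$ on $\cF_z^{(n)}$.

If $\beta$ has an orthonormal eigenbasis $(v_j)$ with eigenvalues $\beta_j$, then
$$\partial_\beta=\sum_j\beta_j\big(a^*(v_j)(v_j\wedge)^*+a(v_j)(v_j\wedge)\big).$$
Since $W(v)a(v_j)W(v)^*=a(v_j)-\langle v_j,v\rangle$, we get
\begin{equation}\tag{6.2}
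W(v)\partial_\beta W(v)^*=\partial_\beta-c(\beta v)
\end{equation}
for finite combinations $v$ of the $v_j$. Strong convergence of resolvents extends this to all $v$ in the domain of $\beta$.

Fix $\eta\in(0,1]$. Regard $\cF$ as a Hilbert module over $C_0(H^0\times[0,\infty))$. Let $g$ act at the parameter $t$ by $W(t\eta b(g))\Gamma(U_g)$, where $\Gamma$ denotes second quantization. This is a unitary action. It is continuous, by the formula $W(v)\exp(u)=\exp(-\|v\|^2/2-\langle v,u\rangle)\exp(u+v)$ for exponential vectors. Let $J=\cK(\cF)$. Both $J$ and $C_0(H^0\times[0,\infty))$ are full invariant corners of the linking algebra of $\cF$. By (C4) and contractibility, $\cO_*(H,B\otimes J)=0$ for all $B$.

For $t>0$ put
$$\theta=\frac t{1+t^2},\qquad\alpha=1-\eta\theta\log T\ge1,\qquad D=t^{-1}\partial_\alpha,\qquad S=(D+i)^{-1}.$$
At $t=0$ define $\varphi(D)=\varphi(0)e$ for $\varphi\in C_0(\R)$, so that $S=-ie$. We claim that
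\begin{equation}\tag{6.3}
C_0(H^0\times[0,\infty))\,\varphi(D)\subset J\qquad(\varphi\in C_0(\R)).
\end{equation}
It suffices to treat $S$, which is constant on the vacuum. On $\cF^{(n)}$, $n\ge1$, it is a continuous matrix-valued function of $t$ and of the commuting operators $T^{(1)},\dots,T^{(n)}$. At $(\lambda_1,\dots,\lambda_n)\in(0,1]^n$ this function has norm at most $t/\sqrt n$, and at most $(1+t^2)/(\eta|\log\lambda_j|)$ for each $j$. As $T$ is compact, the second bound gives the claim on each $\cF^{(n)}$. The first bound allows us to sum over $n$.

{\it Step 3. Estimates.} Put $\alpha'=1-\eta\theta\log T'$, $D'=t^{-1}\partial_{\alpha'}$ and $c=c(b(g))$. By (6.2),
$$g\cdot S=\big(D'-\eta c(\alpha'b(g))+i\big)^{-1}.$$
On $\cF^{(n)}$ we have $\|\partial_{\alpha'}-\partial_\alpha\|\le\sqrt n\|\alpha'-\alpha\|$, while $\partial_\alpha^2$ and $\partial_{\alpha'}^2$ are at least $n$. So $D$ and $D'$ have the same domain, and $\|(D'-D)\xi\|\le\|\alpha'-\alpha\|\,\|D\xi\|$. By (6.1), both $\|\alpha'-\alpha\|$ and $\|(\alpha'-1)b(g)\|$ are $O(\eta\theta)$. The resolvent identity now gives
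\begin{equation}\tag{6.4}
g\cdot S=(D-\eta c+i)^{-1}+O(\eta\theta).
\end{equation}
In particular $\|g\cdot S-S\|=O(\eta)$ uniformly in $t$; at $t=0$ the difference is zero. Also $\|g\cdot\varphi(D)-\varphi(D-\eta c)\|\to0$ as $t\to\infty$, for all $\varphi\in C_0(\R)$.

Next, $\exp(isD^2)=\Gamma(\exp(is\alpha^2/t^2))$. Hence $\|[\exp(isD^2),c]\|\le2|s|t^{-2}\|\alpha^2b(g)\|$. By (6.1) and Fourier approximation,
\begin{equation}\tag{6.5}
\|[\varphi(D),c]\|\to0\quad(t\to\infty)\qquad\text{for even }\varphi\in C_0(\R).
\end{equation}

Finally, let $\varphi$ be even and supported in $[-r,r]$, and put $Y=\varphi(D)\varphi(D-\eta c)$. Then
$$\eta\,\varphi(D)\,c\,\varphi(D-\eta c)=DY-Y(D-\eta c).$$
The right side has norm at most $2r\|Y\|$. By (6.5), the left side has norm $\eta\sqrt{\psi(g)}\,\|Y\|+o(1)$. Therefore
\begin{equation}\tag{6.6}
\|\varphi(D)\,(g\cdot\varphi(D))\|\to0\quad(t\to\infty)\qquad\text{if }\eta\sqrt{\psi(g)}\ge2r+1.
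\end{equation}
All these limits are uniform for $g$ in a compact set.

{\it Step 4. The datum.} Let $\cP\subset M(J)$ be generated by $J$ and the translates of $\varphi(D)$ and $\gamma\varphi(D)$, $\varphi\in C_0(\R)$. It is an $H$-algebra, and $\gamma$ is an invariant multiplier of it. By (6.3), an element of $\cP$ whose norm tends to zero as $t\to\infty$ lies in $J$.

Put $h=(1+D^2)^{-1}$. It commutes with $\gamma$, and $\|[h,(D-\eta c+i)^{-1}]\|\le\|[h,c]\|$. By (6.4) and (6.5), $h$ is central in $M(\cP/J)$. Each $\varphi(D)$ is a limit of elements $h\varphi_j(D)$, which gives (P1). Property (P2) is (6.6). This proves (B1).

Since $D$ is odd, $\gamma(1-2iS)=\gamma(D-i)(D+i)^{-1}$ is a self-adjoint unitary. So
$$q=\tfrac12(1-\gamma),\qquad p=q+i\gamma S$$
are projections, and $p-q$ is locally in $\cP$. For small $\eta$, $p$ is $(K,\varepsilon)$-invariant. This proves (B2).

Let $\cT$ be the algebra of compact operators on $\cF$ at $t=0$, let $\ev$ be evaluation there, and let $q_0$ be the value of $q$. At $t=0$ the projection $e$ is invariant and full, so (C4) gives (B3). The value of $p$ at $t=0$ is $q_0+e$, so (B4) holds with $w=1$. \qed

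\subsection*{\it \S 6.3. Maps to Bott families}

We use Bott periodicity in the following form (\cite{ENN}, \cite[II.5]{Co}): for each $d$ there is an asymptotic morphism $\Theta_t:C_0(\R^{2d})\to\cK$ which induces an isomorphism on $K_0$.

{\bf Proposition 6.4.} {\it Let $\cC=\{C_n\}$ be a disjoint family of finite sets, with uniformly bornologous maps $f:C_n\to M_n$ into members of a Bott family. Suppose $H$ is subordinate to $\cC$ and $\pi(H^0)\cap X=\emptyset$. Then $d_f\circ\pi$ admits Bott data, with $J=0$ and $\cT=\pi^*\bK$.}

{\bf Proof.} Let $Y=\bigcup C_n$. Then $\pi$ takes values in the groupoid $G'$ obtained by restricting the closure in $G$ of $\bigcup C_n\times C_n$ to $\beta Y\setminus Y$. We construct the data over $G'$, with $\cT=\ell^\infty(Y,\cK)/c_0(Y,\cK)$, and pull them back. The injectivity in (B3) is (5.1). Choose $r$ with $\pi(K)\subset\overline{\Delta_r}$.

{\it Step 1. Symbols.} Fix a large number $m$. For $M_n\cong\R^{2d}$, let $\mathbb S$ be the spinor module of $\R^{2d}$, with grading $\gamma$ and self-adjoint Clifford multiplication $c$. Put $q=(1-\gamma)/2$. For $x\in C_n$ define continuous functions on $M_n$ by
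$$\vartheta_x=\tfrac\pi2\min\{1,d(\cdot,f(x))/m\},\qquad\chi_x=(1+d(\cdot,f(x)))^{-1},$$
$$u_x=\gamma\cos\vartheta_x+c(\sigma_{f(x)})\sin\vartheta_x,\qquad P_x=u_x(1-q)u_x.$$
Each $u_x$ is a self-adjoint unitary, and $P_x=q$ outside $B(f(x),m)$. The class $[P_x]-[q]$ is that of the clutching function $c(\sigma_{f(x)}):\mathbb S^+\to\mathbb S^-$. It generates $K_0(C_0(M_n))$, because $\sigma_{f(x)}$ is a homotopy equivalence.

By Definition 2.2, $u_x-u_y$ vanishes at infinity for all $x,y\in C_n$. Let $R$ correspond to $(\rho_+(r),\varepsilon/8)$ in that definition. Treating the points inside and outside $B(f(x),R)$ separately, we find for $d(x,y)\le r$ that
$$\|u_x-u_y\|\le\frac{\pi\rho_+(r)}{2m}+\max\Big\{\frac{\pi R}m,\frac\varepsilon8\Big\}.$$
Choose $m$, independently of $n$, so that this is less than $\varepsilon/4$.

{\it Step 2. Quantization.} Fix $x_n\in C_n$. The functions $P_x$, $\chi_x$ and $u_xu_{x_n}$ lie in $\mathrm{End}(\mathbb S)\otimes C_0(M_n)^+$, and $u_xu_{x_n}$ conjugates $P_{x_n}$ to $P_x$. Extend $\Theta_t$ to this algebra, with values in the operators on $\mathbb S\otimes\cH_0$. For large $t$, functional calculus gives a projection $p^{(n)}$, unitaries $v_x$ and positive contractions $h_x$ arbitrarily close to
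$$\Theta_t(P_{x_n}),\qquad\Theta_t(u_xu_{x_n}),\qquad\Theta_t(\chi_x),$$
with $p^{(n)}-q$, $v_x-1$ and $h_x$ compact. Put $p_x=v_xp^{(n)}v_x^*$.

Since $C_n$ is finite, we may choose $t$, depending on $n$, so that for all $x,y\in C_n$ we have $\|v_x-v_y\|\le\|u_x-u_y\|+\varepsilon/4$ and the following operators have norm at most $1/n$:
\begin{itemize}
\item[(i)] $[h_x,h_y]$, $[h_x,p_y]$ and $[h_x,q]$;
\item[(ii)] $(1-\min\{1,(1+m)h_x\})(p_x-q)$;
\item[(iii)] $(h_x-1/j)_+(h_y-1/j)_+$, for integers $1\le j\le n$ with $d_f(x,y)\ge2j$.
\end{itemize}
This is possible because the corresponding expressions in the symbols vanish.

After a reflection of $\R^{2d}$ if necessary, $[p^{(n)}]-[q]=1$ in $K_0(\cK)$. Choose a rank one projection $e\le1-q$. The projections $p^{(n)}$ and $q+e$ have compact difference and relative index zero. Hence $p^{(n)}=v^{(n)}(q+e)v^{(n)*}$ for a unitary $v^{(n)}$ with $v^{(n)}-1$ compact. Put $w_x=v_xv^{(n)}$. Identify each $\mathbb S\otimes\cH_0$ with $\cH_0$ so that $q$ is independent of $n$ and $e$ is the projection fixed in Section 4.

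{\it Step 3. The datum.} The families $h=(h_x)$, $p-q=(p_x-q)$ and $w-1=(w_x-1)$ define elements of $\cT$. We have $p=w(q+e)w^*$, and both $p$ and $w$ are $(\overline{\Delta_r},\varepsilon)$-invariant. Let $\cP\subset\cT$ be the smallest $C^*$-subalgebra which contains $h$ and $p-q$ and is closed under translates and multiplication by $q$. Let $\ev$ be the inclusion and $q_0=q$. Then (B2) and (B4) hold.

The errors in (i)--(iii) vanish modulo $c_0(Y,\cK)$. So (i) says that $h$ is central in $\cP$, (ii) gives (P1), and (iii) gives (P2). Thus $\cP$ is $d_f$-proper, and (B1) holds with $J=0$. \qed

\subsection*{\it \S 6.4. Proof of Theorem 1.1}

{\bf Theorem 6.5.} {\it Let $H$ be a groupoid over $G$ and let $\psi$ be a continuous function on $H$ with null fibres. Then $H$ is null in either of the following cases:
\begin{itemize}
\item[(1)] $\psi$ is of negative type;
\item[(2)] $H$ is subordinate to $\cC$ and $\psi=d_f\circ\pi$, with $\cC$ and $f$ as in Proposition 6.4.
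\end{itemize}}

{\bf Proof.} The hypotheses pass to groupoids over $H$. By Lemma 5.2(3) we may assume that $H$ is $\sigma$-compact. In case (2) we may also assume $\pi(H^0)\cap X=\emptyset$, by Lemma 5.2(1) and (5). Now combine Proposition 6.2 with Proposition 6.3 or 6.4. \qed

{\bf Proof of Theorem 1.1.} The null families obey (F1)--(F3) by Proposition 5.4. Let $\cC$ and $k$ be as in (F4), or as in (F5) with $k=d_f$, and suppose that every $\cC[k\le R]$ is null. Let $H$ be subordinate to $\cC$, and put $\psi=k\circ\pi$. A groupoid over $H$ on which $\psi\le R$ is subordinate to $\cC[k\le R+1]$. So $\psi$ has null fibres. In the case (F4), $\psi$ is of negative type, because each tuple in $\pi(H^z)$ is a limit of tuples from members of $\cC$. Theorem 6.5 shows that $H$ is null.

Thus the null families obey all five rules, and every family in $\fF$ is null. If $\{X\}\in\fF$, then $G$ is null, since it is subordinate to $\{X\}$. In particular $K_*(N^\sharp\rtimes G)=0$, and Proposition 4.4 finishes the proof. \qed

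\section{The reduced conjecture and limits of finite groups}

{\bf Proof of Theorem 1.3.} We only use that $X$ is of Bott type. The decomposition into annuli in \cite[Section 4]{CWY}, with the Mayer-Vietoris sequence for Roe algebras \cite{HRY}, reduces the conjecture to subspaces which are coarse disjoint unions of finite sets. So let $X=\bigsqcup C_n$, with uniform coarse embeddings $f:C_n\to M_n$ into members of a Bott family. In the proof of Proposition 6.4 we now have $G'=G|_{\beta X\setminus X}$, and $d_f$ is a proper function on $G'$.

Put $A=\cT\rtimes G'=C^*_{\max}(X)/\cK$ and $A_r=C^*(X)/\cK$. By Theorem 1.1 and the five lemma, it suffices to show that the quotient map $\lambda:A\to A_r$ is an isomorphism on $K$-theory. Let $\cT',A',A_r'$ be the same algebras formed with $\cH_0\otimes\cH_0$ in place of $\cH_0$. The maps $a\mapsto a\otimes e$ identify $K_*(A)$ with $K_*(A')$ and $K_*(A_r)$ with $K_*(A'_r)$.

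Take the $(\overline{\Delta_m},1/m)$-Bott data on $G'$ constructed in Proposition 6.4. Let $Q_m\subset\cT'$ be the closed span of the pointwise tensor products of $\cT$ and $\cP_m$. It is $d_f$-proper. Put $I_m=Q_m\rtimes G'$.

The composition $I_m\to A'\to A'_r$ is injective. Indeed, by (P2) all elements of $h_\delta C_c(G',Q_m)h_\delta$ are supported in one compact set. For such elements the norm in $I_m$ is at most a constant times the supremum norm, and the latter is at most the norm in $A'_r$. So the kernel meets the closure of $h_\delta I_mh_\delta$ trivially, and it is therefore annihilated by every $h_\delta$. By (P1) it is zero.

Regard $I_m$ as a subalgebra of $A'_r$. Then $A_r$ acts on it by the multipliers $a\otimes1$. The projections $1\otimes p_m$ and $1\otimes q$, followed by the maps $I_m\to A'$, give
$$\iota:K_*(A_r)\to\textstyle\prod_m K_*(A')/\bigoplus_m K_*(A').$$
Apply (D1)--(D3), with the unitaries $1\otimes w_m$, once in $A'$ and once in $A'_r$. We find that $\iota\circ\lambda_*$ and $\lambda_*\circ\iota$ are the diagonal embeddings of $K_*(A)$ and of $K_*(A_r)$. The first fact shows that $\lambda_*$ is injective, and the second that it is surjective. \qed

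{\bf Proof of Theorem 1.4.} The index $n$ defines an invariant continuous map $\beta X\setminus X\to\beta\mathbb N\setminus\mathbb N$. Let $Z_\omega$ be its fibre over $\omega$, and let $\Lambda_\omega$ be the limit of the marked groups along $\omega$. Label the arrows in the closure of $\{(x,xu):x\in X\}$ by the word $u$. This defines a continuous proper homomorphism $G|_{Z_\omega}\to\Lambda_\omega$.

We claim that a groupoid $H$ over $G|_{Z_\omega}$ is null if its image lies in a subgroup $\Lambda\subset\Lambda_\omega$ which has a series as in the theorem. We argue by induction on the length $j$ of the series. Let $Q$ be the top quotient. Apply Theorem 6.5(1) to the pull-back of a proper function of negative type on $Q$. This allows us to assume that the induced homomorphism $\phi:H\to Q$ has finite image. If $j=1$, Lemma 5.2(4) now applies.

Let $j>1$, and put $S(z)=\phi(H^z)$. Then $S(\br g)=\phi(g)S(\bs g)$, and $S(z)\subset S(z')$ for $z'$ near $z$. By Lemma 5.2(1) we may assume that $\#S$ is constant, so that $S$ is locally constant. By Lemma 5.2(2) we may assume that $S$ is constant. Then $\phi(H)$ lies in the stabilizer of $S$, a finite subgroup of $Q$. Its preimage in $\Lambda$ has a series of length $j-1$, since a group with an a-T-menable subgroup of finite index is a-T-menable. This proves the claim.

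Let $A$ be the quotient of $N^\sharp\rtimes G$ over $\beta X\setminus X$. It is a $C(\beta\mathbb N\setminus\mathbb N)$-algebra, and its fibres have zero $K$-theory by the claim and (C1). Each fibre is the inductive limit of the direct summands of $A$ over clopen neighbourhoods. By compactness, any class in $K_*(A)$ vanishes on each piece of a finite clopen partition, and so is zero. Lemma 5.2(5) and exactness give $K_*(N^\sharp\rtimes G)=0$, and Proposition 4.4 applies. \qed

\end{document}
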